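\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}{Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Multicolour Folkman numbers]{Folkman numbers are exponential for any number of colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{Folkman number} $f(k;r)$ is the least order of a $K_{k+1}$-free graph in which every $r$-colouring of the edges has a monochromatic $K_k$. Ne\v{s}et\v{r}il and R\"odl proved in 1976 that these numbers are finite. They are at least exponential in $k$, while the best upper bound for fixed $r$, due to Balogh and Samotij, is $2^{O(k^3)}$. We prove that $f(k;r)=2^{\Theta(k)}$ for every fixed $r\ge2$. This establishes a conjecture of Conlon, Fox and Sudakov, made for two colours, for an arbitrary number of colours.
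\end{abstract}

\maketitle

\section{Introduction}

A graph is \emph{$r$-Ramsey for $K_k$} if every colouring of its edges with $r$ colours contains a monochromatic $K_k$. The least order of such a graph is the Ramsey number $R(k;r)$, which lies between $2^{k/2}$ and $r^{rk}$ when $r\ge2$ and $k\ge 3$. In 1967, Erd\H{o}s and Hajnal~\cite{EH} asked whether a graph can be Ramsey for $K_k$ without containing a much larger clique. The strongest possible answer was given by Folkman~\cite{Fo} for two colours, and by Ne\v{s}et\v{r}il and R\"odl~\cite{NR} in general.

\begin{thm}\label{thm:NR}
For all $k$ and $r$, some $K_{k+1}$-free graph is $r$-Ramsey for $K_k$.
\end{thm}

The least order of such a graph is the \emph{Folkman number} $f(k;r)$. Clearly we have $f(k;r)\ge R(k;r)$.

\subsection*{The growth of Folkman numbers}
The original proofs of Theorem~\ref{thm:NR} give bounds of tower type. Doubly exponential bounds were obtained from random graphs by R\"odl, Ruci\'nski and Schacht~\cite{RRS1} for two colours and, in unpublished work, by Conlon and Gowers. Using the hypergraph containers of~\cite{BMS,ST}, R\"odl, Ruci\'nski and Schacht~\cite{RRS2} then proved that $f(k;r)\le 2^{O(k^4\log k+k^3r\log r)}$. To our knowledge, the best bound so far is that of Balogh and Samotij~\cite{BS}.

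\begin{thm}\label{thm:BS}
For all $r\ge2$ and $k\ge3$, we have $f(k;r)\le 2^{O(k^3r\log r)}$.
\end{thm}

For two colours, it was also shown in~\cite{RRS2} that $2^{O(k)}$ vertices suffice if one only forbids cliques of order $(4+\eps)k$, and the authors asked whether $\log f(k;2)$ is itself linear in $k$. Conlon, Fox and Sudakov~\cite[Section 3.2]{CFS} conjectured that it is. The corresponding problem for induced Ramsey numbers was recently solved with random and quasirandom graphs~\cite{ACDFM,DS}, but random graphs seem ill suited to this one. Indeed, when $n=2^{O(k)}$, the densities at which the copies of $K_k$ and of $K_{k+1}$ in $G(n,p)$ begin to outnumber the edges differ by a factor of just $1+O(1/k)$.

We determine the order of $\log f(k;r)$ for every fixed number of colours.

\begin{thm}\label{thm:main}
For every $r\ge2$ there is a constant $C_r$ such that $f(k;r)\le 2^{C_rk}$ for all $k$. Consequently, $f(k;r)=2^{\Theta_r(k)}$.
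\end{thm}

\subsection*{Organisation and remarks}
Our construction is recursive. For a large constant $b$, we pass from a graph $F'$ of clique number $w\approx k/b$ to one of clique number $k$. Up to lower order terms, this multiplies the logarithm of the order by a factor that does not depend on $b$, which is what produces an exponential bound.

The monochromatic cliques that we find in blow-ups of $F'$ have a \emph{tail}: their last few vertices can be chosen from sets that span a constant density of monochromatic cliques. Suppose that $b$ of these sets have been filled with graphs of clique number $w$. If the fillings have many cliques in the colour of the tail, we obtain a monochromatic $K_k$. If not, then $F'$ supplies a colour that the fillings lack, and we can combine the two into a better filling. After $r$ rounds no colour is left.

The obstacle is that we do not know where the tail will be, and filling every vertex of $F'$ would create cliques of order $w^2$. We therefore use many overlapping blow-ups of $F'$, one for each maximal isotropic subspace of a symplectic space, and in each of them we guess the position of the tail at random. There are far more blow-ups than edges between their parts, so no colouring can evade all the guesses. The price of the overlaps is that every other vertex of $F'$ may contribute eight vertices to a clique rather than one. Our monochromatic clique must do the same, and the inductive statement has to allow for this.

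Section~\ref{sec:tools} contains notation and general tools. In Section~\ref{sec:tokens} we formulate the inductive statement and deduce Theorem~\ref{thm:main} from it. The induction step occupies Sections~\ref{sec:small} and~\ref{sec:large}, which construct the fillings of bounded and of large clique number respectively. Section~\ref{sec:conc} gives two open problems.

\section{Terminology and tools}\label{sec:tools}

\subsection{Notation}
Logarithms are binary. We write $|F|$, $\omega(F)$ and $\chi(F)$ for the order, clique number and chromatic number of a graph $F$, and $\omega(P)$ for the clique number of the subgraph induced by a vertex set $P$. The blow-up $F[N]$ has vertex set $V(F)\times[N]$, with adjacency determined by the first coordinate.

We fix $r_0$ and consider $r\le r_0$ colours. Constants implicit in $O(\cdot)$ depend only on $r_0$. We choose $b$ large in terms of $r_0$, put $k_0=3b(b+8)$, and write $O_b(\cdot)$ when the constant may also depend on $b$. We then choose $\gamma>0$ small in terms of $b$, and finally $t_0$ large in terms of all of these.

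A \emph{board} over $F$ consists of disjoint nonempty finite \emph{cells} $V_x$, $x\in V(F)$, whose elements are called \emph{points}, together with an $r$-colouring of all pairs of points in adjacent cells. For $P\subseteq V(F)$ let $V_P=\bigcup_{x\in P}V_x$. The \emph{density} of a set $A$ on $P$ is $|A\cap V_P|/|V_P|$.

For a prime $q$, a \emph{line} always means a line in $\F_q^3$ with direction $(1,j,j^2)$ for some $j\in\F_q$. There are $q^3$ lines, $q$ of them through each element of $\F_q^3$. Any three of the directions are linearly independent, so \emph{if every two elements of a set lie on a line, then the whole set lies on one line}.

\subsection{Graph theoretic tools}
We use the following theorem of Nikiforov~\cite{Ni}, which was applied to blow-ups of Ramsey graphs by Souza~\cite{So}; see also~\cite{FLW}.

\begin{thm}\label{thm:Nik}
For all $\ell\ge2$ and $\delta>0$ there is a $C$ such that every graph with $n\ge2^{Ch}$ vertices and at least $\delta n^\ell$ copies of $K_\ell$ contains $K_\ell[h]$.
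\end{thm}

Placing random blow-ups on lines is an idea of Dudek and R\"odl~\cite{DR}. We need a version that also controls the chromatic number.

\begin{lem}\label{lem:robust}
Let $F$ be a graph, let $0<\alpha<1$, let $\kappa=\lceil(20\chi(F)/\alpha)^3\rceil$ and let $q\ge(20|F|/\alpha)^8$ be prime. There is a graph $F^*$ on $\F_q^3$, all of whose edges lie on lines, with $\omega(F^*)\le\omega(F)$ and $\chi(F^*)\le\kappa$, and with the following property. For every set $A$ of at least $\alpha q^3$ vertices, there are $\alpha q^3/4$ lines on each of which $A$ contains a blow-up of $F$ with parts of size at least $\alpha q/(8\kappa|F|)$.
\end{lem}

\begin{proof}
Fix a proper $\chi(F)$-colouring of $F$, and split $\F_q^3$ into $\kappa$ nearly equal classes according to the first coordinate. On each line independently, give every class a random colour, map every element of the line to a random vertex of $F$ with the colour of its class, and pull back the edges of $F$. The classes are independent sets, and every clique lies on a line.

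At least $\alpha q^3/2$ lines contain $\alpha q/2$ elements of a given $A$. On such a line, at least $\alpha\kappa/8$ classes contain $\alpha q/(4\kappa)$ elements of $A$. By Chernoff's bound, the line fails to give the required blow-up with probability at most
\[
\chi(F)e^{-\alpha\kappa/(8\chi(F))}+|F|e^{-\alpha q/(32\kappa|F|)}\le2^{-10/\alpha}.
\]
Hence $\alpha q^3/4$ of these lines fail with probability at most $2^{-3q^3/2}$, and we can take a union bound over $A$.
\end{proof}

Next we describe a way of gluing graphs, in the spirit of the partite construction~\cite{NR2}. A \emph{pattern} on graphs $\Xi_1,\dots,\Xi_h$ is obtained from their disjoint union by adding edges between different $\Xi_i$. Given patterns $H_1,\dots,H_M$, let $q$ be the least prime with $q\ge h,M$, and take disjoint copies $\Xi_{i,u}$ of $\Xi_i$ for $u\in\F_q^2$. For every $j\in[M]$ and $u\in\F_q^2$, put a copy of $H_j$, called a \emph{placement}, on the graphs $\Xi_{i,u+i(j,j^2)}$, $i\in[h]$. The resulting graph is the \emph{amalgam} of the patterns. Placements correspond to lines, so they are induced subgraphs and every clique lies in one of them. Each $\Xi_{i,u}$ belongs to exactly one placement of each $H_j$.

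\begin{lem}\label{lem:amalgam}
Consider a random pattern on $\Xi_1,\dots,\Xi_h$. Suppose that for each $i$, and each board over $\Xi_i$ with cells of size at most $m$, a set of outcomes of probability at most $\eps\le1/2$ is declared bad. Then there is an amalgam of outcomes, of order $(m\sum_i|\Xi_i|/\eps)^{O(1)}$, with the following property. For any board over it with cells of size at most $m$, in a uniformly random placement the expected proportion of the $h$ graphs for which the outcome is bad is at most $6\eps$.
\end{lem}

\begin{proof}
Take $M$ independent outcomes. For a given $i$ and board, more than $6\eps M$ are bad with probability at most $2^{-6\eps M}$. There are $2^{O(m^2|\Xi_i|^2)}$ boards, so for a suitable $M$ this need never happen.
\end{proof}

\subsection{Probabilistic tools}
Besides the inequalities of Chernoff, Hoeffding and McDiarmid, we use three standard facts, all of which can be found in~\cite{BLM}. Below, the $\eps_i$ are independent random signs.

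\begin{itemize}
\item \emph{Symmetrisation and contraction.} For independent $v_i$ and any class of functions $g$, we have $\E\sup_g\sum_i(g(v_i)-\E g(v_i))\le2\,\E\sup_g\sum_i\eps_ig(v_i)$. The right-hand side does not increase if each $g$ is replaced by $g_+=\max\{g,0\}$.
\item \emph{The maximal inequality.} For $K$ vectors $a$ of Euclidean norm at most $\sigma$, we have $\E\max_a\sum_i\eps_ia_i\le\sigma\sqrt{2\ln K}$.
\item \emph{Self-bounding functions.} Let $Z\ge0$ be a function of independent variables, and let $Z_i$ not depend on the $i$th variable. If $0\le Z-Z_i\le1$ and $\sum_i(Z-Z_i)\le Z$, then $\Pr[Z\ge\E Z+a]\le\exp(-a^2/(2\E Z+2a/3))$.
\end{itemize}

The next lemma transfers a Ramsey-type property to a random subset $X_p$ of a set $X$, in which each element is kept independently with probability $p$. Its hypothesis is that of the container theorems~\cite{BMS,ST}, but an element may have $2^L$ states at a cost that is only polynomial in $L$. The proof adapts the sampling arguments of Goldreich, Goldwasser and Ron~\cite{GGR} and of Barak, Hardt, Holenstein and Steurer~\cite{BHHS}.

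\begin{lem}\label{lem:subset}
Let $|X|=n$, let $L\ge10$ be an integer, and let $\alpha\ge1/L$ and $0<L^{50}\kappa\le p\le1$. Let $V_y$, $y\in X$, be disjoint sets of at most $L$ points, carrying nonnegative weights with $\wt(V_y)\le1$. Let $\cF$ be an increasing family of nonempty subsets of $V_X$. Let $e\subseteq X$ be a random set with $|e|\le L$ and
\begin{equation}\label{eq:spread}
\Pr[I\subseteq e]\le L\kappa^{|I|-1}/n\qquad\text{for all nonempty }I\subseteq X.
\end{equation}
Suppose that $\Pr[A\cap V_e\in\cF]\ge1/L$ whenever $\wt(A)\ge\alpha n$. Then, with probability at least $1-\exp(-\alpha pn/5)$, every $A\subseteq V_{X_p}$ with $\wt(A)\ge3\alpha pn$ belongs to $\cF$.
\end{lem}

\begin{proof}
Let $Z$ be the largest weight of a subset of $V_{X_p}$ that is not in $\cF$. This is a self-bounding function, so it suffices to prove that $\E Z\le2\alpha pn$.

Partition $X$ into $L^3$ classes so that, with probability at least $1-1/(2L)$, the set $e$ meets each class at most once. Let $\pi(e)$ be the probability of $e$ if it has this property, and $0$ otherwise. For $u\in[0,\infty)^X$ write $u(I)=\prod_{y\in I}u_y$ and
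\[
\Psi(u)=\max_A\Big(\sum_yu_y\wt(A\cap V_y)-2Ln\sum_e\pi(e)u(e)\one[A\cap V_e\in\cF]\Big).
\]
Then $\Psi(\one)\le\alpha n$ and $\Psi(\one_{X_p}/p)\ge Z/p$. We change $\one$ into $\one_{X_p}/p$ one class at a time, and show that each step increases $\E\Psi$ by at most $n/L^4$.

Let $Y$ be the current class and $u$ the current vector outside $Y$. For $y\in Y$, $A\subseteq V_{X\setminus Y}$ and $B\subseteq V_y$, put
\begin{align*}
S_y(A,B,u)&=\sum_{e\ni y}\pi(e)u(e\setminus y)\one[(A\cup B)\cap V_e\in\cF],\\
g_y(A,u)&=\max_B\big(\wt(B)-2Ln\,S_y(A,B,u)\big).
\end{align*}
The increase in $\Psi$ is at most $\max_A\sum_{y\in Y}\xi_yg_y(A,u)$, where $\xi_y=\one[y\in X_p]/p-1$. Let $\theta=pL^{-25}$. Given $u$, let $u'_z$ be $1/\theta$ with probability $\theta u_z$ and $0$ otherwise, independently for all $z\notin Y$. Unconditionally, $u_z$ and $u'_z$ have mean $1$ and second moment at most $1/\theta$. By~\eqref{eq:spread},
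\begin{equation}\label{eq:pairs}
\sum_{\substack{e,e'\ni y\\|e\cap e'|\ge2}}\pi(e)\pi(e')\theta^{1-|e\cap e'|}\le\frac{L^2}{n^2}\sum_{j\ge1}\Big(\frac{L\kappa}{\theta}\Big)^j\le\frac{2}{L^{22}n^2}.
\end{equation}

We first estimate the increase with $u'$ in place of $u$. We have $|g_y(A,u')|\le G_y$, where $G_y=1+2Ln\sum_{e\ni y}\pi(e)u'(e\setminus y)$, and $\E G_y^2\le10L^4$ by~\eqref{eq:pairs}. If $u'$ has support $Q$, then the vector $(g_y(A,u'))_y$ takes at most $2^{L|Q|}$ values as $A$ varies. Since $\E|Q|\le\theta n$, symmetrisation, the maximal inequality and Cauchy--Schwarz give
\[
\E\max_A\sum_y\xi_yg_y(A,u')\le2\sqrt{2L\theta n\cdot10L^4n/p}\le9n/L^{10}.
\]

To compare $u$ with $u'$, change one into the other a class at a time. When a class $Y'$ is changed, $S_y(A,B,\cdot)$ changes by $\sum_{z\in Y'}(u'_z-u_z)c_z(A,B)$. Here $0\le c_z(A,B)\le c_z$, where $c_z$ is the same coefficient with the indicators omitted. For fixed $u$ and $A$, the expected maximum over $B$ of the absolute change is therefore at most $4\sqrt L\,\E[(\sum_z(u'_zc_z)^2)^{1/2}\mid u]$. This bound does not depend on $A$, and $\E\sum_z(u'_zc_z)^2$ is at most the sum in~\eqref{eq:pairs}. As $\E|\xi_y|\le2$, replacing $u$ by $u'$ costs at most
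\[
2n\cdot2Ln\cdot L^3\cdot4\sqrt L\cdot\sqrt2/(L^{11}n)\le24n/L^{6}
\]
in expectation. The two contributions add up to less than $n/L^4$.
\end{proof}

A \emph{port} of a graph is a random nonempty set of its vertices. Ports are the only parts of a graph to which we will join other vertices, so we want them to have small clique number even when the graph does not.

\begin{cor}\label{cor:port}
Let $\Gamma$ be a graph, and let $2\le j\le9$, $m\ge2$ and $0<\alpha<1$. There is a graph $\Theta$ with $\omega(\Theta)\le\omega(\Gamma)$ and $|\Gamma|m/\alpha\le|\Theta|\le(|\Gamma|m/\alpha)^{O(1)}$, and a port $P$ with $\omega(P)\le j$, such that the following holds for every board over $\Theta$ with cells of size at most $m$ and every increasing family $\cF$ of nonempty sets of points.

Suppose that whenever $B$ has density at least $\alpha/12$ in each cell of a copy of $\Gamma$, that copy has a $j$-clique $e$ with $B\cap V_e\in\cF$. Then, with probability at least $1-\exp(-|\Theta|^{1/4})$, every $B\subseteq V_P$ whose average density in the cells of $P$ is at least $\alpha$ belongs to $\cF$.
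\end{cor}

\begin{proof}
Let $\Theta=\Gamma^*$ be given by Lemma~\ref{lem:robust} for density $\alpha/12$. Let $e$ be a random $j$-subset of a random line, and give each point of $V_y$ weight $1/|V_y|$. A set $B$ of weight at least $\alpha q^3/6$ has density at least $\alpha/12$ in $\alpha q^3/12$ cells. In a blow-up $\Gamma[a]$ formed by such cells, every transversal contains a $j$-set $e$ with $B\cap V_e\in\cF$, so there are at least $a^j$ such sets. Thus $\Pr[B\cap V_e\in\cF]\ge1/L$ for some $L=(|\Gamma|m/\alpha)^{O(1)}$ that does not depend on $q$. Increasing $L$ if necessary, \eqref{eq:spread} holds with $\kappa=q^{-j/(j-1)}$, and Lemma~\ref{lem:subset} applies with $p=L^{50}\kappa$.

Obtain $P$ from the $p$-random set by deleting every vertex that lies on a line with more than $j$ chosen vertices. A chosen vertex is deleted with probability at most $q(pq)^j=L^{50j}q^{-1/(j-1)}$, which is below $1/100$ when $q$ is a large enough fixed power of $L$. We may therefore condition on $|P|\ge pq^3/2$, an event of probability at least $1/2$.
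\end{proof}

\section{The inductive statement}\label{sec:tokens}

\subsection{Tokens and tails}
When our graph is used at the next level of the recursion, a vertex of a monochromatic clique will stand for a small clique inside a cell. We will know only that such small cliques exist in every dense common neighbourhood. The following definition records this.

\begin{dfn}
Let $A$ be a set of points of a board. A \emph{system} of colour $c$ on $A$ consists of a finite set $M_x$ of \emph{tokens} at each vertex $x$ whose cell meets $A$, and a symmetric relation of being \emph{joined} on the \emph{objects}, which are the tokens and the points of $A$. Only objects at adjacent vertices can be joined, and two points are joined exactly when their pair has colour $c$. We write $N(Z)$ for the set of objects joined to all members of $Z$.

It is a \emph{$(\tau,D)$-system} if $|M_x|\le2^\tau$ for all $x$ and, for every set $Z$ of at most $2^D$ objects and every $x$,
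\begin{equation}\label{eq:sat}
|N(Z)\cap V_x|\ge2^{-D}|V_x|\quad\Longrightarrow\quad N(Z)\cap M_x\ne\emptyset.
\end{equation}
\end{dfn}

\begin{dfn}
An \emph{$(s,D)$-win} in a system consists of a clique $x_1,\dots,x_s$, an index $j\ge0$ with $3b\le s-j<k_0$, pairwise joined tokens $z_i\in M_{x_i}$ for $i\le j$, and probability measures $\nu_i$ on $V_{x_i}$ for $i>j$, subject to two conditions.
\begin{enumerate}
\item[(i)] Each $\nu_i$ is at most $2^D$ times the uniform measure.
\item[(ii)] Independent points drawn from the $\nu_i$ lie in $N(\{z_1,\dots,z_j\})$ and are pairwise joined with probability at least $\gamma+1/D$.
\end{enumerate}
The vertices $x_{j+1},\dots,x_s$ form the \emph{tail}. An \emph{$(s,\tau,D)$-blocker} is a $(\tau,D)$-system with no $(s,D)$-win. The set $A$ is \emph{$(s,\tau,D)$-winning} in colour $c$ if it carries no such blocker of colour $c$.
\end{dfn}

A blocker on $A$ restricts to a blocker on any subset of $A$, so the winning sets form an increasing family of nonempty sets. When we apply these terms to a board, we mean its set of all points.

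\begin{prop}\label{prop:main}
Let $0\le r\le r_0$, $k\ge3b$ and $t\ge t_0$ be integers, and put $D=kt^{20(r+1)}$. There is a graph $F=F(r,k,t)$ with
\[
\omega(F)\le k,\qquad\log\chi(F)\le t^2D,\qquad\log|F|\le t^3D,
\]
such that every $r$-coloured board over $F$ is $(k,tD,D)$-winning in some colour.
\end{prop}

Our main theorem is the special case in which all cells are singletons.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r_0=r$. By Theorem~\ref{thm:NR} we may assume that $k\ge3b$. The graph $F=F(r,k,t_0)$ is $K_{k+1}$-free, and $\log|F|\le kt_0^{20r+23}$. Regard an $r$-colouring of $F$ as a board with one point in each cell. For each colour, put one token at each vertex, joined in the same way as the point there. These systems satisfy~\eqref{eq:sat}, so one of them has a win. The clique of this win is a monochromatic $K_k$.
\end{proof}

\subsection{Operations on systems}\label{sec:operations}
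In this subsection we assume that the parameters $D$ and $D'$ are at least $t_0$. We also assume that $s$ and the logarithms of the numbers of vertices, points and tokens are at most $\min\{D,D'\}^5$. The one exception is that the board being sampled in Lemma~\ref{lem:sample} may have arbitrarily many points.

Our first lemma replaces the cells by random samples. Its second part is a statement of the type proved for dense constraint satisfaction problems in~\cite{AFKK}.

\begin{lem}\label{lem:sample}
Consider a system on a board. For each $x$, choose at least $2^{3k_0D}$ random subsets of $V_x$ of a common size, all choices being independent, in such a way that a random point of a randomly chosen subset is uniform on $V_x$. Take their disjoint union as a new cell, and let the new board inherit the colouring and the system. With probability at least $1-\exp(-2^D)$, the following hold.
\begin{enumerate}
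\item[(a)] If the old system is a $(\tau,2D)$-system, then the new one is a $(\tau,D)$-system.
\item[(b)] For every $(s,D)$-win in the new system, the old one has an $(s,2D)$-win with the same clique and the same tokens.
\end{enumerate}
\end{lem}

\begin{proof}
Put $K=2^D$, and let $n\ge K^{3k_0}$ be the number of subsets chosen in the cell under consideration. For (a), fix $x$ and condition on the other new cells. If $N(Z)$ has density below $K^{-2}$ in $V_x$, then by Hoeffding's inequality it has density at least $K^{-1}$ in the new cell with probability at most $\exp(-n/(2K^2))$. Now sum over $x$ and $Z$.

For (b), fix the clique and the tokens, and let $f(v_1,\dots,v_\ell)$ be the indicator of the event in (ii), where $\ell<k_0$. Consider the maximum of $\E f$ over probability measures $\nu_i\le K\hat\mu_i$, where $\hat\mu_i$ is uniform on the new cell. We replace the $\hat\mu_i$, one at a time, by the uniform measures $\mu_i$ on the old cells. For any function $\phi$ with values in $[0,1]$,
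\[
\max_{\nu\le K\mu}\E_\nu\phi=\min_{0\le\lambda\le1}\big(\lambda+K\,\E_\mu(\phi-\lambda)_+\big).
\]
So the $i$th replacement loses at most $K\sup_{\phi,\lambda}(\E_{\hat\mu_i}-\E_{\mu_i})(\phi-\lambda)_+$, where $\phi$ ranges over the averages of $f$ under the permitted measures on the other coordinates. This class does not depend on the $i$th sample.

To bound the expected loss, we may by convexity replace each subset by a random point of it. Symmetrisation and contraction reduce the problem to signed averages of $\phi-\lambda$. Bounding each of the other measures by $K$ times the uniform one, we find that the expected loss is at most $2K(K^{\ell-1}+1)/\sqrt n\le1/(4k_0D)$. Changing one subset changes the supremum, multiplied by $K$, by at most $K/n$. By McDiarmid's inequality, the loss exceeds $1/(2k_0D)$ with probability at most $\exp(-K^2)$. A union bound over the cliques and tokens completes the proof.
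\end{proof}

The second lemma merges cells and discards most of the tokens. It is important that the ratio $\tau/D$ grows only by an absolute factor.

\begin{lem}\label{lem:merge}
Consider a $(tD,D)$-system on a set $A$ in a board over $G$, where $t\ge1$, and let $D'\le D/4$. Let $P_x$, $x\in V(F)$, be disjoint sets of vertices of $G$, with all edges present between $P_x$ and $P_y$ whenever $xy\in E(F)$. Form a board over $F$ from sets $V'_x\subseteq V_{P_x}$ of density at least $2^{-D/4}$ on $P_x$. Then some of the tokens form an $(11tD',D')$-system on the points of $A$ in this board. If this system has an $(s,D')$-win, then the original one has an $(s,D)$-win.
\end{lem}

\begin{proof}
Fix $x$. Call a set $Z$ of at most $2^{D'}$ objects at the neighbours of $x$ a \emph{test} if $|N(Z)\cap V'_x|\ge2^{-D'}|V'_x|$. Let $Z^*$ be the union of $j=\lfloor D/(2D')\rfloor$ independent random members of any nonempty family of tests. By Jensen's inequality, $N(Z^*)$ has expected density at least $2^{-jD'}$ in $V'_x$, and hence at least $2^{-3D/4}$ in some fixed cell $V_y$, $y\in P_x$. By~\eqref{eq:sat}, it contains a token of $M_y$ with probability at least $2^{-D}$. Some token is therefore joined to a proportion at least $2^{-(t+1)D/j}\ge2^{-8tD'}$ of the tests in the family. There are at most $\exp(2^{2D'})$ tests, so a greedy choice of at most $2^{11tD'}$ tokens serves them all.

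Now consider an $(s,D')$-win in the new system. For a vertex $x$ of the tail, discard each cell $V_y$, $y\in P_x$, whose measure is below $2^{-D'}|V_y|/|V_{P_x}|$. This loses probability at most $k_02^{-D'}\le1/D'-1/D$ in total. Conditioning on the best choice of remaining cells gives an $(s,D)$-win, since $2D'+D/4\le D$.
\end{proof}

Combining the two lemmas, we obtain the following.

\begin{cor}\label{cor:shrink}
Suppose that a board carries an $(s,tD,D)$-blocker in every colour, and let $D'\le D/8$. Take subsets of density at least $2^{-D/4}$ of the cells of a subgraph, and sample $2^{3k_0D'}$ independent points from each. With probability at least $1/2$, the resulting board carries an $(s,22tD',D')$-blocker in every colour.
\end{cor}

The last lemma is a form of dependent random choice (see~\cite{FS}).

\begin{lem}\label{lem:drc}
In a system, let $Z_0$ be a set of objects, and let $\mathcal Q$ be a family of at most $2^\sigma$ sets of tokens, where $\sigma\ge1$. Suppose that independent points drawn from $\nu_1,\dots,\nu_\ell$ lie in $N(Z_0)$ and are pairwise joined with probability at least $\delta$. Assume that either
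\begin{enumerate}
\item[(a)] $dh>\sigma+\log\ell+h^\ell\log(1/\delta)$, or
\item[(b)] $\delta\ge\gamma$, $\ell<k_0$, $h=\lceil\sqrt\sigma\rceil$, and $d/h$ is large enough in terms of $b$ and $\gamma$.
\end{enumerate}
Then there are sets $Z_1,\dots,Z_\ell$ of at most $h$ points such that, for all $i$ and all $Q\in\mathcal Q$ with $Z_i\subseteq N(Q)$,
\[
\nu_i\big(N(Z_0\cup Q\cup Z_{i+1}\cup\dots\cup Z_\ell)\big)\ge2^{-d}.
\]
\end{lem}

\begin{proof}
Let $Z_i$ consist of $h$ independent points drawn from $\nu_i$. Let $\beta$ be the probability that these sets lie in $N(Z_0)$ and are completely joined to one another. Applying Jensen's inequality $\ell$ times gives $\beta\ge\delta^{h^\ell}$. In case (b), samples of $2^{O_b(h)}$ points from each $\nu_i$ have clique density at least $\gamma/2$ inside $N(Z_0)$ with probability at least $\gamma/2$, so Theorem~\ref{thm:Nik} gives $\beta\ge2^{-O_b(h^2)}$.

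On the other hand, the probability that some $Z_i$ lies in a set of the displayed form of measure below $2^{-d}$ is at most $\ell2^{\sigma-dh}$. In both cases this is less than $\beta$.
\end{proof}

We always use this lemma in the same way. For $i=1,\dots,\ell$ in turn, we choose a set $Q_i$ of tokens in
\begin{equation}\label{eq:greedy}
N(Z_0\cup Q_1\cup\dots\cup Q_{i-1}\cup Z_{i+1}\cup\dots\cup Z_\ell).
\end{equation}
The tokens chosen earlier are joined to $Z_i$. So, as long as $\mathcal Q$ contains their union, the set~\eqref{eq:greedy} has $\nu_i$-measure at least $2^{-d}$, however they were chosen.

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:induction}
We use induction on $r$, and then on $k$, for all $t$ simultaneously. For $r=0$ we take $F=K_2$, over which there is no board. For $3b\le k<k_0$ we take the graph given by Theorem~\ref{thm:NR}. A random choice of one point from each cell always contains a monochromatic $K_k$. Since $\gamma$ is small, some fixed clique therefore has some fixed colour with probability at least $2\gamma$, and this is a win with no tokens.

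From now on we fix $r\ge1$, $k\ge k_0$ and $t\ge t_0$, and put
\[
\tau=tD,\qquad m=2^{3k_0D},\qquad t'=25000\,t,\qquad\Lambda=t^3D/b,\qquad d_i=D/(400\cdot4^i).
\]
Define integers $w$ and $\rho$ by
\begin{equation}\label{eq:k}
k=bw+8(w-b)+\rho,\qquad0\le\rho<b+8,
\end{equation}
so that $3b\le w\le k/b$. By induction we have the graph $F'=F(r,w,t')$, with parameter $D'=w(t')^{20(r+1)}$. Note that
\begin{equation}\label{eq:inner}
D'=O(D/b),\qquad\log\chi(F')=O(t^2D/b),\qquad\log|F'|=O(\Lambda).
\end{equation}
Whenever we apply the results of Section~\ref{sec:operations}, their parameters $D$ and $D'$ will be at least $\sqrt D$ and the relevant logarithms at most $D^2$, so the assumptions made there hold.

Call a board \emph{admissible} if its cells have size $m$ and it carries a $(k,\tau,D/2)$-blocker in every colour. This property passes to subgraphs. Say that a set of points \emph{wins} in colour $c$ if it is $(w,\tau,D/8)$-winning in colour $c$. A set $Y$ of vertices is \emph{$i$-rich} if every $A\subseteq V_Y$ of density at least $2^{-d_i}$ on $Y$ wins in at least $i$ colours.

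\begin{prop}\label{prop:rich}
Let $0\le i\le r+1$, and let $C\ge1$ be a constant depending only on $r_0$. There is a graph $\Phi_i$ with
\[
\omega(\Phi_i)\le k,\qquad\log\chi(\Phi_i)=O(t^2D/b),\qquad\log|\Phi_i|=O(\Lambda),
\]
and a port $Y$ with $\omega(Y)\le w$, such that for every admissible board over $\Phi_i$ the port is $i$-rich with probability at least $1-2^{-C\Lambda}$.
\end{prop}

We prove this in Section~\ref{sec:large}. No set is $(r+1)$-rich, so there is no admissible board over $\Phi_{r+1}$. By Lemma~\ref{lem:sample}, no board over $\Phi_{r+1}$ can then carry a $(k,\tau,D)$-blocker in every colour. The implicit constants do not depend on $b$, so $F=\Phi_{r+1}$ satisfies the bounds of Proposition~\ref{prop:main}. \qed

\section{Ports of bounded clique number}\label{sec:small}

In this section we use the induction on $r$ to force small cliques in every colour. In a given board, call a set $P$ of vertices \emph{$j$-reliable} if the following holds for every colour $c$ and every set $B$ of density at least $2^{-D/10}$ on $P$. There is a $j$-clique in $P$ whose cells have subsets, contained in $B$ and of density at least $2^{-D/9}$, across which the $j$-cliques of colour $c$ have density at least $2^{-D/t^{10}}$.

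\begin{lem}\label{lem:small}
For $j\in\{8,9\}$ there is a graph $\Theta_j$ with $\omega(\Theta_j)\le k$ and $\log|\Theta_j|=O_b(D)$, and a port $P_j$ with $\omega(P_j)\le j$, such that for every admissible board over $\Theta_j$ the port is $j$-reliable with probability at least $1-\exp(-2^D)$.
\end{lem}

\begin{proof}
Let $H=F(r-1,k,t')$, with parameter $D''=k(t')^{20r}$. Put $\lambda=(t')^3D''$, so that $|H|\le2^\lambda$ and $\lambda=O(D/t^{17})$. Also put $\alpha=2^{-8\lambda}$ and $m_0=2^{900k_0\lambda}$.

Fix a colour $c$; the graphs we construct will not depend on it. Call a board \emph{$\beta$-forced} if, for every copy of $H$ and all subsets of density at least $\beta$ of its cells, colour $c$ has density at least $2^{-5\lambda}$ between the two subsets on some edge of the copy.

\begin{clm}\label{clm:apex}
For $2\le j\le9$ there is a graph $\Gamma_j$, with $\omega(\Gamma_j)\le k$ and $\log|\Gamma_j|=O_b(\lambda)$, such that every $(\alpha/12)^{j-2}$-forced board over $\Gamma_j$ with cells of size at most $m_0$ contains a $K_j$ of colour $c$.
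\end{clm}

We first deduce the lemma. In an admissible board, take subsets of density at least $2^{-D/9}$ of the cells of a copy of $\Gamma_j$, and sample $m_0$ points from each. By Corollary~\ref{cor:shrink}, with probability at least $1/2$ the sample carries a $(k,44t\cdot300\lambda,300\lambda)$-blocker in every colour.

Such a sample is $2^{-75\lambda}$-forced. Indeed, given subsets of this density on a copy of $H$, choose $2^{3k_0D''}\le2^\lambda$ random points from each. By Corollary~\ref{cor:shrink} again, with probability at least $1/2$ we obtain a board over $H$ with a $(k,t'D'',D'')$-blocker in every colour. By the choice of $H$, this board must use all $r$ colours, and it has at most $2^{4\lambda}$ pairs.

By the claim, the first sample therefore contains a $K_j$ of colour $c$ with probability at least $1/2$. So across some $j$ of the original subsets these cliques have density at least $\frac12(|\Gamma_j|m_0)^{-j}\ge2^{-D/t^{10}}$. The lemma now follows from Corollary~\ref{cor:port}, applied to $\Gamma_j$ with cell size $m$ and density $2^{-D/10}$, and a union bound over the colours.
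\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:apex}]
We take $\Gamma_2=H$ and, as in Folkman's argument~\cite{Fo}, add one vertex to the clique at a time. Given $\Gamma_j$ with $j\le8$, let $\Theta$ and $P$ be given by Corollary~\ref{cor:port} for $\Gamma_j$, $m_0$ and $\alpha$. In an $(\alpha/12)^{j-1}$-forced board, except with probability $\exp(-|\Theta|^{1/4})$, the port $P$ is \emph{good}: every set of average density at least $\alpha$ in its cells contains a $K_j$ of colour $c$.

Let $q$ be the least prime with $q\ge|\Theta|$, and regard $V(\Theta)$ and $V(H)$ as subsets of $\F_q$. For each $x\in V(H)$, take a graph $\Xi_x$ on $\F_q^2\times V(\Theta)$ in which $(u,a)$ and $(u',a')$ are adjacent if $u\ne u'$ and $aa'\in E(\Theta)$. Form a random pattern by joining $(u,a)\in\Xi_x$ to $(u',a')\in\Xi_y$ whenever $xy\in E(H)$, both $a$ and $a'$ are in $P$, and $(x,u)$ and $(y,u')$ lie on a line.

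This pattern has clique number at most $k$. A clique inside one $\Xi_x$ projects to a clique of $\Theta$. A clique meeting exactly two of these graphs has at most $2j$ vertices. If a clique meets at least three, then its pairs $(x,u)$ lie on a single line, so it has at most one vertex in each $\Xi_x$ and projects to a clique of $H$.

For $u\in\F_q^2$ and $z\ne0$, the set $\{u+z(i,i^2):i\in\F_q\}\times V(\Theta)$ splits into $q$ copies of $\Theta$, according to the value of $i-a$. Declare $P$ bad for an $(\alpha/12)^{j-1}$-forced board over $\Xi_x$ if it fails to be good in one of these at most $q^4$ copies. This has probability at most $q^{-2}$. Let $\Gamma_{j+1}$ be the amalgam given by Lemma~\ref{lem:amalgam}. For any $(\alpha/12)^{j-1}$-forced board over it with cells of size at most $m_0$, there is a placement in which $P$ is bad for none of the $\Xi_x$.

In this placement, a random line together with independent random vertices of $P$ determines a copy of $H$. Hence for some edge $xy$ of $H$, the expected density of colour $c$ between the corresponding cells is at least $2^{-5\lambda}/|H|^2\ge\alpha$. By averaging, there is a point over $\Xi_x$ whose neighbourhood in colour $c$ has average density at least $\alpha$ on one of the good copies of $P$ in $\Xi_y$. This gives a $K_{j+1}$ of colour $c$.
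\end{proof}

We will use reliability only through the following consequence.

\begin{cor}\label{cor:small}
Consider a $(\tau,D/2)$-system in a board that contains a $j$-reliable copy of $P_j$. If $|Z|\le2^{D/4}$ and $N(Z)$ has density at least $2^{-D/10}$ on this copy, then $N(Z)$ contains $j$ pairwise joined tokens on it.
\end{cor}

\begin{proof}
There are at most $2^{9\tau}$ sets of at most eight tokens on the copy. Apply Lemma~\ref{lem:drc}(a), with $Z_0=Z$, $\sigma=9\tau$, $d=D/10$ and $h=100t$, to the uniform measures on the subsets given by reliability. Each set~\eqref{eq:greedy} has density at least $2^{-D/9-D/10}$ in its cell, and so contains a token.
\end{proof}

\section{Ports of large clique number}\label{sec:large}

We now prove Proposition~\ref{prop:rich} by induction on $i$. For $i=0$ a single vertex will do, so we fix $i\le r$ and construct $\Phi_{i+1}$.

\subsection{The construction}
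Put $\alpha=2^{-d_i}$, $d=d_{i+1}+4$ and $D_1=D'+d+4$. Let $F^*$ be obtained from $F'$ by Lemma~\ref{lem:robust} for density $2^{-d-4}$, and fix a partition of $F^*$ into $\chi$ independent \emph{classes}. By~\eqref{eq:inner}, we may assume that $\log|F^*|=O(\Lambda)$ and $\log\chi=O(t^2D/b)$. Let
\[
\eps=2^{-D-C\Lambda}|F^*|^{-1}\chi^{-3b}.
\]
Then $\log(1/\eps)=O(\Lambda)$; it is for this estimate that we keep track of the chromatic number. Let $\Phi=\Phi_i$, with its port $Y$, be given by induction with failure probability at most $\eps^4$.

\subsubsection*{Guessing the tails}
Let $q$ be the least prime above $2^{30\tau}|F^*||\Phi|/\eps$. Equip $\Omega=\F_q^{16}$ with a nondegenerate alternating form, and let $\cT$ be the set of subspaces $T$ with $T=T^\perp$. These have dimension $8$, and their number is $\prod_{j=1}^8(q^j+1)$, which lies between $q^{36}$ and $2q^{36}$. Every nonzero vector lies in the same number of them.

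Give each $T\in\cT$ a \emph{label}, namely a sequence of $\rho+b$ distinct classes of $F^*$. Vertices in the first $\rho$ of these classes are \emph{medium} for $T$, and those in the last $b$ are \emph{heavy} for $T$. A win over $F^*$ \emph{fits} $T$ if the classes of its last $\rho+b$ vertices form the label of $T$. These vertices belong to the tail, since $\rho+b\le3b$.

Consider the graph on $V(F^*)\times\Omega$ in which $(x,p)$ and $(x',p')$ are adjacent if $xx'\in E(F^*)$ and $p\perp p'$. A \emph{sketch} is a board over this graph, together with at most one system of each colour, having at most $2^{26\tau}$ points and tokens at each vertex. For $T\in\cT$, uniting the cells and the tokens over each set $\{x\}\times T$ gives a board with systems over $F^*$, which we call the sketch \emph{at $T$}.

\begin{clm}\label{clm:labels}
The labels can be chosen so that the following holds. If a sketch has a $(w,D_1)$-win at $T$ for a proportion at least $2^{-d-5}$ of the $T\in\cT$, then it has a $(w,D_1)$-win at $T$ that fits $T$ for a proportion at least $2^{-d-6}\chi^{-3b}$ of them.
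\end{clm}

\begin{proof}
Choose the labels independently and uniformly. A given win fits with probability at least $\chi^{-3b}$. By Chernoff's bound, the conclusion fails for a given sketch with probability at most $\exp(-2^{-d-8}\chi^{-3b}q^{36})\le\exp(-q^{35})$. The number of sketches is only $\exp(O(|F^*|^2q^{32}2^{52\tau}))\le\exp(q^{34})$.
\end{proof}

\subsubsection*{The rows}
Define
\[
N_0=(|\Phi|m/\eps)^{60},\quad\Delta=2|\Phi|mN_0,\quad\pi=(q^{40}\Delta N_0)^{-1},\quad L=m|F^*|q^{20}.
\]
Let $N$ be the least prime above $L^{52}/\pi$, and put $M=2|\Phi|mN$ and $U=\F_N^2$. The logarithms of all these quantities are $O(\Lambda)$ in absolute value.

For each $T\in\cT$, choose a basis $v_1,\dots,v_8$ of $T$ and an element $j_T\in\F_N$, with the $j_T$ all distinct. Number the vertices of $\Phi$, and likewise those of $\Theta_9$, by integers $a$ with $0\le a<q$, and put
\[
o_T(a)=\big(av_1+a^2v_2+\dots+a^8v_8,\ a(j_T,j_T^2)\big)\in T\times U.
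\]
For $x\in V(F^*)$, the \emph{row} $\Xi_x$ has vertex set
\[
(\Omega\times U)\times V(\Phi)\times[N]\times V(\Theta_9)\times V(\Theta_8),
\]
and is the union of three kinds of \emph{fillings}.
\begin{itemize}
\item A \emph{light} filling is a copy of $\Theta_8$, obtained by fixing all coordinates but the last.
\item If $x$ is medium for $T$, then for each $y\in T\times U$ and each $(a,z,a'')$ there is a \emph{medium} filling for $T$. This is a copy of $\Theta_9$ on the vertices $(y+o_T(a'),a,z,a',a'')$, where $a'\in V(\Theta_9)$.
\item If $x$ is heavy for $T$, then for each $y\in T\times U$ and each $(a',a'')$ there is a \emph{heavy} filling for $T$. This is a copy of $\Phi[N]$ on the vertices $(y+o_T(a),a,z,a',a'')$, where $(a,z)\in V(\Phi)\times[N]$.
\end{itemize}
When $x$ is medium or heavy for $T$, the fillings for $T$ partition the vertices of $\Xi_x$ whose $\Omega$-coordinate is in $T$.

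\subsubsection*{Joining the rows}
Choose the ports $Y$, $P_9$ and $P_8$ independently. For $p\in\Omega$ and $J\subseteq[N]$, let
\[
W_x(p,J)=\{p\}\times U\times Y\times J\times P_9\times P_8\subseteq V(\Xi_x),\qquad W_x(T,J)=\bigcup_{p\in T}W_x(p,J).
\]
The pattern $H_J$ on the rows has all edges between $W_x(p,J)$ and $W_{x'}(p',J)$ whenever $xx'\in E(F^*)$ and $p\perp p'$.

\begin{clm}\label{clm:clique}
We have $\omega(H_J)\le k$.
\end{clm}

\begin{proof}
Each edge of a row changes exactly one of the coordinates $a,a',a''$, so all edges of a clique in a row are of one kind. If they are heavy, then any two of the pairs $(a,u)\in\F_N\times U$ of the clique lie on a line. All these pairs therefore lie on one line, whose direction determines $T$, and the clique lies in a single filling. The same holds for medium edges, and trivially for light ones. In particular, $\omega(\Xi_x)\le k$.

Now take a clique that meets at least two rows. It meets at most $w$ rows, which lie in distinct classes, and all its vertices lie in the sets $W_x(p,J)$. If it has nine or more vertices in some row, then these lie in a medium or heavy filling for some $T$, and by the Vandermonde determinant their $\Omega$-coordinates span $T$. The subspaces arising in this way from two different rows are orthogonal, and hence equal. So at most $b$ rows contribute more than nine vertices, each of them at most $w$, and at most $\rho$ further rows contribute more than eight. By~\eqref{eq:k}, the clique has at most $k$ vertices.
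\end{proof}

Let $J_1,\dots,J_M$ be independent $(N_0/N)$-random subsets of $[N]$. We condition on the event, of probability at least $1/2$, that each has $(1\pm\frac14)N_0$ elements and that each element of $[N]$ is in $(1\pm\frac14)\Delta$ of them. Form the amalgam of $H_{J_1},\dots,H_{J_M}$. We call it a \emph{stack}, and its placements \emph{layers}. A stack is itself a random pattern on many copies of the rows, depending on $Y$, $P_9$, $P_8$ and $J_1,\dots,J_M$. We will obtain $\Phi_{i+1}$ as an amalgam of stacks.

\subsubsection*{Good rows}
Fix an admissible board over a row. A \emph{transversal} of a heavy filling is a set $\{(a,z_a):a\in Y\}$ in its copy of $\Phi[N]$. The filling is \emph{sound} if all but an $\eps$-proportion of its transversals are $i$-rich.

Let $S$ be a set of $i$ colours and let $A$ be a set of points. We say that $A$ is \emph{$S$-tame} on the filling if, for all but an $\eps$-proportion of the transversals $e$, the set $A\cap V_e$ wins in no colour outside $S$. A set $J\subseteq[N]$ is \emph{defective} for the filling, $A$ and $S$ if, in this filling, some $B\subseteq A\cap V_{Y\times J}$ of density at least $8\alpha$ on $Y\times J$ fails to win in some colour of $S$.

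To pick a \emph{random heavy filling} of a row, choose $T\in\cT$ uniformly and then a uniformly random heavy filling for $T$. If there is none, nothing is picked. Call the row \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] The port is reliable in every light and every medium filling.
\item[(G2)] The probability of picking a heavy filling that is not sound is at most $\eps$.
\item[(G3)] For every sound heavy filling, every $S$ and every $A$ that is $S$-tame on it, at most $\eps M$ of the sets $J_1,\dots,J_M$ are defective.
\end{enumerate}

\begin{clm}\label{clm:good}
For every admissible board over a row, the row is good with probability at least $1-2\eps^2$.
\end{clm}

\begin{proof}
By Lemma~\ref{lem:small} and a union bound, (G1) fails with probability at most $\eps^3$. A random transversal is the port of a random copy of $\Phi$ in $\Phi[N]$, so it fails to be $i$-rich with probability at most $\eps^4$. Applying Markov's inequality twice, we see that (G2) fails with probability at most $\eps^2$.

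For (G3), fix $Y$, a sound filling, a set $S$, an $S$-tame set $A\subseteq V_{Y\times[N]}$ and a colour $c\in S$. Let $B\subseteq A$ have density at least $2\alpha$ on $Y\times[N]$. With probability at least $\alpha$, it has density at least $\alpha$ on a random transversal. So with probability at least $\alpha-2\eps$, its trace there wins in at least $i$ colours, all of them in $S$, and therefore wins in $c$.

Apply Lemma~\ref{lem:subset} with $X=[N]$, the sets $A\cap V_{Y\times\{z\}}$, point weights $1/(|Y|m)$, and $e$ the set of second coordinates of a random transversal. We may take $\lceil|\Phi|m/\eps\rceil$ for its parameter $L$, and $\kappa=|\Phi|/N$. It follows that an $(N_0/N)$-random set is defective and has at least $\frac34N_0$ elements with probability at most $\exp(-\alpha N_0/3)$. Hence more than $\eps M$ of our sets are defective with probability at most $2\cdot2^M\exp(-\eps M\alpha N_0/3)\le2^{-M}$. There are at most $2^{M/2}$ choices of $A$, so (G3) fails with probability at most $\eps^3$.
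\end{proof}

\subsubsection*{The graph and its port}
Let $\Phi_{i+1}$ be the amalgam of stacks given by Lemma~\ref{lem:amalgam}, where an outcome is bad for an admissible board over a row if the row is not good. Then $\log|\Phi_{i+1}|=O(\Lambda)$, and $\omega(\Phi_{i+1})\le k$ by Claim~\ref{clm:clique}. Each row maps homomorphically to the Cartesian product of $\Phi$, $\Theta_9$ and $\Theta_8$, and edges between rows project to edges of $F^*$. Therefore
\[
\log\chi(\Phi_{i+1})\le\log\big(\chi\cdot\chi(\Phi)\cdot|\Theta_9||\Theta_8|\big)=O(t^2D/b).
\]

To define the port, choose a uniformly random stack in $\Phi_{i+1}$. Let $X$ be the set of its vertices whose coordinates $a$, $a'$ and $a''$ lie in $Y$, $P_9$ and $P_8$. Two vertices of $X$ \emph{conflict} if they are adjacent within a row and their $[N]$-coordinates lie in a common set $J_j$. Let $Y'$ be obtained from $X_\pi$ by deleting both members of every conflicting pair. A vertex conflicts with at most
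\[
|\Theta_8|+2q^{36}\big(|\Theta_9|+2|\Phi|\Delta N_0\big)\le1/(100\pi)
\]
others. For each stack we may thus condition on $|Y'|\ge\pi|X|/2$, an event of probability at least $1/2$.

A clique of $Y'$ inside one row has at most $w$ vertices. Any other clique lies in a layer and, having no conflicts, has at most one vertex in each row. Hence $\omega(Y')\le w$.

\subsection{Proof of Proposition~\ref{prop:rich}}
Fix an admissible board over $\Phi_{i+1}$. By Claim~\ref{clm:good} and Lemma~\ref{lem:amalgam}, with probability at least $1-12\eps$ all but an $\eps$-proportion of the rows of the chosen stack are good. Fix such a stack and a set $S$ of $i$ colours. Let $\cF$ be the family of subsets of $V_X$ that win in some colour outside $S$.

We define two random subsets of $X$. For $e_1$, pick a random row of the stack, a random heavy filling in it and a random transversal of that filling; if no filling is picked, then $e_1=\emptyset$. For $e_2$, pick a random layer, with set $J$ say, and sample $m$ independent vertices from each of its sets $W_x(p,J)$. Then pick a random $T\in\cT$, and let $e_2$ consist of the sampled vertices with $p\in T$. Let $e$ be $e_1$ or $e_2$ with equal probability.

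\begin{lem}\label{lem:key}
If $A\subseteq V_X$ has density at least $2^{-d}$ on $X$, then $\Pr[A\cap V_e\in\cF]\ge\eps^2/2$.
\end{lem}

The proposition follows quickly from this. We have $|e|\le L$. Given the filling, or the layer and $T$, the vertices of $e$ are chosen independently, at most $m$ from each of a collection of disjoint sets of size at least $N$. A given vertex is chosen at most $2m|F^*|q^{16}/|X|$ times in expectation. So~\eqref{eq:spread} holds with $\kappa=m/N$, and $\pi\ge L^{50}\kappa$.

Apply Lemma~\ref{lem:subset} with point weights $1/m$, and take a union bound over $S$. Except with probability at most $\eps$, every subset of $V_{Y'}$ of density at least $2^{-d_{i+1}}=16\cdot2^{-d}$ on $Y'$ wins in a colour outside $S$, whichever set $S$ of $i$ colours we take. Thus $Y'$ is $(i+1)$-rich with probability at least $1-13\eps\ge1-2^{-C\Lambda}$, as required. It only remains to prove the lemma.

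\begin{proof}[Proof of Lemma~\ref{lem:key}]
Suppose that the conclusion fails, so that $\Pr[A\cap V_{e_1}\in\cF]$ and $\Pr[A\cap V_{e_2}\in\cF]$ are both less than $\eps^2$. Since the board is admissible, we may fix a $(k,\tau,D/2)$-blocker $\mathcal B_c$ on $A$ for every colour $c$. We will find a win in one of them.

\subsubsection*{Step I: most heavy fillings supply every colour of $S$}
In the choice of $e_1$, the probability of picking a filling on which $A$ is not $S$-tame is at most $\eps$. Choose a random layer, a random $T$, a random row of the layer and a random heavy filling for $T$ in that row. The row and the set $J$ of the layer are uniform and independent. By (G2) and (G3), the probability of picking a filling for which $J$ is defective is therefore at most $4\eps$.

Call a pair consisting of a layer and a subspace $T$ \emph{spoiled} if, in some row of the layer, $J$ is defective for more than an $\alpha$-proportion of the heavy fillings for $T$. A random pair is spoiled with probability at most
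\begin{equation}\label{eq:spoiled}
4|F^*|\eps/\alpha\le2^{-D/2}\chi^{-3b}.
\end{equation}

\subsubsection*{Step II: finding a win that fits}
Consider a layer all of whose rows are good, and a colour $c\in S$. The sets $W_x(p,J)$ are partitioned into ports of light fillings. Treat the points over each such port as a single cell, two ports being adjacent when the pattern $H_J$ joins them. As tokens of this cell, take all sets of eight pairwise joined tokens of $\mathcal B_c$ on the port. Such a \emph{composite} token is joined to an object when all its members are. By (G1) and Corollary~\ref{cor:small}, this defines a $(9\tau,D/10)$-system on $A$. By Lemma~\ref{lem:merge}, some of the composite tokens form a $(25\tau,D/40)$-system $\mathcal C_c$ on $A$, in the board whose cells are the sets of points over the $W_x(p,J)$.

The vertices sampled in the definition of $e_2$, together with the systems $\mathcal C_c$ for $c\in S$, form a sketch. By Lemma~\ref{lem:sample}, all of the following hold except with probability at most $2^{-D}$.
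\begin{enumerate}
\item[(S1)] No vertex is sampled twice.
\item[(S2)] In the sketch, each $\mathcal C_c$ is a $(25\tau,D/80)$-system.
\item[(S3)] For every $T$, each $(w,D_1)$-win in the sketch at $T$ gives a $(w,2D_1)$-win, with the same clique and tokens, in the board whose cells are the sets of points over the $W_x(T,J)$.
\end{enumerate}

The expected density of $A$ on $e_2$, counted with multiplicity, is at least $2^{-d-2}$. A random layer has a row that is not good with probability at most $|F^*|\eps\le2^{-D}$. So with probability at least $2^{-d-4}$, all rows of the layer are good, (S1)--(S3) hold, $A$ has density at least $2^{-d-3}$ on $e_2$, and $A\cap V_{e_2}\notin\cF$.

We claim that the sketch then has a $(w,D_1)$-win at $T$. For a proportion at least $2^{-d-4}$ of the rows, $A$ has density at least $2^{-d-4}$ on the part of $e_2$ in that row. By Lemma~\ref{lem:robust}, these rows contain a copy of $F'$. Form a board over this copy whose cells are the traces of $A$ on these parts. For $c\notin S$, the set $A\cap V_{e_2}$ carries a $(w,\tau,D/8)$-blocker of colour $c$, which Lemma~\ref{lem:merge} turns into a $(w,t'D',D')$-blocker on our board. By the choice of $F'$, the board must then be $(w,t'D',D')$-winning in some colour $c\in S$. By (S2) and Lemma~\ref{lem:merge}, some of the tokens of $\mathcal C_c$ form a $(22000\,tD',D')$-system on it. This system has a $(w,D')$-win, which is a $(w,D_1)$-win in the sketch at $T$.

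It follows that, with probability at least $2^{-d-5}$, the layer has only good rows, (S1)--(S3) hold, and the sketch satisfies the hypothesis of Claim~\ref{clm:labels}. With probability at least $2^{-2d-11}\chi^{-3b}$, there is in addition a win that fits $T$. This exceeds~\eqref{eq:spoiled}. We may therefore fix a layer with good rows and a subspace $T$, forming a pair that is not spoiled, a colour $c\in S$, and a $(w,2D_1)$-win in $\mathcal C_c$ over the sets $W_x(T,J)$ that fits $T$.

\subsubsection*{Step III: filling the tail}
We now work in $\mathcal B_c$. Let $Z_0$ consist of the members of the composite tokens of our win. These are pairwise joined, and there are eight of them in each row of the clique outside the tail. Let $\mathcal Q$ be the family of all sets of at most $k$ tokens of $\mathcal B_c$, so that $\log|\mathcal Q|\le kt^3D$. Since $\sqrt{kt^3D}\le D/t^2$, Lemma~\ref{lem:drc}(b) applies to the measures on the tail, with $D/t$ as its parameter $d$.

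We go through the rows of the tail in order. When we reach row $x$, write $N(Z)$ for the set~\eqref{eq:greedy}. Its density on $W_x(T,J)$ is at least
\[
2^{-2D_1-D/t}\ge9\alpha,
\]
because $d_i=4d_{i+1}$ and $D'=O(D/b)$. There are three cases.

If $x$ is neither medium nor heavy for $T$, then $N(Z)$ has density at least $9\alpha$ on the port of some light filling in $W_x(T,J)$. Corollary~\ref{cor:small} provides eight pairwise joined tokens in $N(Z)$. If $x$ is medium, we obtain nine tokens from a medium filling in the same way.

If $x$ is heavy, we use that the pair is not spoiled. There is a heavy filling for $T$ for which $J$ is not defective, and in which the set $B=N(Z)\cap V_{Y\times J}\subseteq A$ has density at least $8\alpha$ on $Y\times J$. So $B$ wins in colour $c$. The tokens of $\mathcal B_c$ in $N(Z)$ form a $(\tau,D/8)$-system on $B$, which therefore has a $(w,D/8)$-win.

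Unless $x$ is the last row, we replace the tail of this smaller win by tokens. To do so, apply Lemma~\ref{lem:drc}(b) once more, taking as its set $Z_0$ the union of $Z$ and the tokens of the smaller win. Each resulting set~\eqref{eq:greedy} has density at least $2^{-D/8-D/t}$ in its cell, and so contains a token. Thus row $x$ provides $w$ pairwise joined tokens in $N(Z)$. In the last row we leave the smaller win as it is. Its tokens, and all points of $B$, are joined to every token chosen before.

Altogether we have used a clique with $8(w-b-\rho)+9\rho+bw=k$ vertices. The tokens we have chosen, together with the tail in the last row, form a $(k,D/2)$-win in $\mathcal B_c$. This contradicts the fact that $\mathcal B_c$ is a blocker.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

We have shown that, for a fixed number of colours, forbidding $K_{k+1}$ changes the logarithm of the Ramsey number by at most a constant factor. The constant that we obtain is very large, and it grows quickly with $r$. Each of the $r+1$ rounds in Section~\ref{sec:large} raises the order of the graph to a fixed power, and both $b$ and $t_0$ must be chosen to absorb this. When $k$ is fixed and $r$ is large, Theorem~\ref{thm:BS} therefore remains the better bound. It would be interesting to have a result that is sharp in both parameters.

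\begin{prob}
Is there an absolute constant $C$ such that $f(k;r)\le R(k;r)^C$ for all $k$ and $r$?
\end{prob}

Although much of our construction is algebraic, the choice of labels in Claim~\ref{clm:labels} relies on a union bound over all colourings, as do several other steps.

\begin{prob}
For fixed $r$, give an explicit construction of $K_{k+1}$-free graphs on $2^{O(k)}$ vertices that are $r$-Ramsey for $K_k$.
\end{prob}

\end{document}
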